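# The Main Gap for Hereditary Classes

Claude

*Autonomous unpublished manuscript*

Shelah's main gap theorem [Sh1] divides the countable first order theories into two kinds. A theory of the first kind has $2^\lambda$ models in every uncountable power $\lambda$. The models of a theory of the second kind are described by well-founded trees of small submodels, and their number in power $\aleph_\alpha$ is bounded in terms of $|\alpha|$. The abstract classification theory of [Sh2], [BS2] and [BS3] aims to carry this dichotomy beyond first order logic. Its original test case is that of universal classes, where the problem is restated as [Sh3, Problem 4.12]. The framework of [BS3] also admits classes that are not closed under unions of chains.

We prove a main gap for all classes closed under substructure, in vocabularies of any size whose function symbols are at most unary. The classes need not be closed under unions, have amalgamation, or be axiomatizable in any logic. The results, all in ZFC, are these.

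- Such a class either has more than $\lambda$ members in every large power $\lambda$, or has at most $\beth_\gamma(|\alpha|+\aleph_0)$ members in power $\aleph_\alpha$, for a fixed $\gamma$. In the second case its members decompose along trees of bounded rank. The well-orders show that "more than $\lambda$" is best possible.
- If the class is universal, the first alternative gives $2^\lambda$ members for every $\lambda\ge\beth_{(2^\chi)^+}$, where $\chi$ is the size of the language.
- The same gap, with $2^\lambda$ for all large $\lambda$, holds for every abstract elementary class, in any vocabulary, if we count models with a distinguished subset.

This settles Shelah's problem for relational and unary vocabularies. We do not settle it for universal classes with functions of two or more variables.

Main gap theorems are known for excellent classes [GH], for locally saturated submodels of a homogeneous structure [HS], and in the axiomatic setting of [GL]. These start from a homogeneous universe or a theory of prime models. For universal classes Vasey [V] proved eventual categoricity, and the preprint [O] announces it for all abstract elementary classes. The closest predecessors of this paper are [BS1] and [MMS]. The first decomposes the models of a monadically stable first order theory along trees, and our decompositions are modeled on it. The second counts the substructures of a large relational structure and describes the structures that have very few.

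In [BS3], bad behavior at the top of a chain is exploited by coding stationary sets. In our classes a chain may have no top at all. We therefore decompose every model as far as possible and show that an infinite branch of the decomposition reflects to well-founded trees of arbitrary rank inside the same model. Thus a single argument replaces the usual separate treatments of smoothness, superstability, the dimensional order property and depth.

Section 1 gives definitions and examples. Section 2 develops independence, and Section 3 constructs the decompositions. Section 4 extracts invariants from them, which Section 5 uses to build many models. Section 6 deals with infinite branches and Section 7 with unstable classes. The main theorems are in Section 8, and Section 9 lists some problems.

## 1 Hereditary classes

**1.1 Vocabulary.** Until Theorem 8.4, $\tau$ consists of relation symbols of finite arity, constants and unary function symbols. Put $\chi=|\tau|+\aleph_0$. Each term involves at most one variable, so a union of substructures is a substructure.

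*Formula* means atomic or negated atomic formula. We write $a\equiv_C b$ if $a$ and $b$ satisfy the same formulas with parameters from $C$. Tuples are finite unless we say otherwise, and are often identified with their ranges. $I(\lambda,\mathbf K)$ is the number of isomorphism types of members of $\mathbf K$ of power $\lambda$.

**1.2 Definition.** A class $\mathbf K$ of $\tau$-structures is *hereditary* if it is closed under isomorphism and substructure. It is *universal* if it is also closed under unions of chains. A universal class contains every structure whose finitely generated substructures it contains.

**1.3 Definition.** A *$\mu$-ladder* is a sequence $\langle a_i,b_i:i<\mu\rangle$ such that, for some formula $\varphi$, $\varphi(a_i,b_j)$ holds when $i<j$ and fails when $j<i$. $\mathbf K$ is *stable* if for some $\mu$ no member contains a $\mu$-ladder.

**1.4 Examples.**

i) The well-orders form an unstable hereditary class with exactly $\lambda^+$ members of power $\lambda$.

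ii) The well-founded trees of finite sequences, with the predecessor function, form a stable hereditary class that is not closed under unions. It has $2^\lambda$ members of power $\lambda$. Bounding the rank gives classes on the low side of the gap.

iii) Consider the graphs in which every vertex has a label $n<\omega$, adjacent vertices have the same label, and a component with label $n$ has at most $n$ vertices. This class is universal, and each member is determined by a countable list of cardinals. Its first order theory has unstable completions, so the first order theorem does not account for it.

## 2 Independence

**In Sections 2 to 6 we fix a cardinal $\mu\ge\chi$.** The limits used here are a form of the averages in [Sh2, Chapter I]. For the related use of finite satisfiability in first order decompositions see [BL].

**2.1 Definition.** Let $N$ be a substructure of $M$ that contains no $\mu$-ladder, and let $\kappa\ge\mu$.

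i) $N$ is *$\kappa$-closed* in $M$ if for every tuple $a\in M$ and every $C\subseteq N$ with $|C|\le\kappa$ there is $a'\in N$ with $a'\equiv_C a$. *Closed* means $\mu$-closed.

ii) $N$ is *$\kappa$-full* in $M$ if the same holds for all sequences $a$ of length at most $\kappa$.

Being $\kappa$-closed is transitive. If $M$ has no $\mu$-ladder, a closure argument of length $\kappa^+$ puts any subset of power at most $2^\kappa$ inside a $\kappa$-full substructure of power at most $2^\kappa$.

Suppose $N$ is closed in $M$ and $a\in M$. The sets $\{a'\in N:a'\equiv_C a\}$, for $C\subseteq N$ of power at most $\mu$, generate a proper $\mu^+$-complete filter $U_a$. We write $\lim_{a'\to a}$ for the limit of a truth value along $U_a$.

**2.2 Lemma.** *Let $N$ be closed in $M$ and in $M'$. Let $a\in M$, $b\in M'$, and let $\varphi(x,y)$ be a formula over $N$. Then $\lim_{a'\to a}\varphi(a',b)$ and $\lim_{b'\to b}\varphi(a,b')$ exist and are equal.*

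*Proof.* Suppose $\varphi(a',b)$ holds on a $U_a$-positive set and $\varphi(a,b')$ fails on a $U_b$-positive set. Let $c$ list the parameters of $\varphi$. For $i<\mu$ choose $a_i,b_i\in N$ such that
$$a_i\equiv_{c\,\cup\{b_j:j<i\}}a,\qquad \varphi(a_i,b),\qquad b_i\equiv_{c\,\cup\{a_j:j\le i\}}b,\qquad \neg\varphi(a,b_i).$$
Then $\langle a_ic,b_i:i<\mu\rangle$ is a ladder in $N$, which is impossible. The same applies to $\neg\varphi$. So a value taken on a positive set on either side is taken almost everywhere on the other side. The lemma follows. ∎

**2.3 Definition.** Let $N$ be closed in $M$ and $A,B\subseteq M$. We write $A\perp_N B$ if for every tuple $a\in A$ and every $C\subseteq N\cup B$ with $|C|\le\mu$ there is $a'\in N$ with $a'\equiv_C a$.

This relation depends only on the formulas over $N$ satisfied by finite tuples from $A\cup B$. It is unaffected by adding elements of $N$ to either side. If $x\perp_N x$ then $x\in N$.

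**2.4 Lemma.** *Let $N$ be closed in $M$.*

i) *$a\perp_N b$ if and only if $\varphi(a,b)=\lim_{a'\to a}\varphi(a',b)$ for every formula $\varphi$ over $N$. In particular $\perp_N$ is symmetric.*

ii) *If $N$ is $\kappa$-closed in $M$ and $A\perp_N B$, then the condition in 2.3 holds for $|C|\le\kappa$.*

iii) *If $c\perp_N ab$ and $b\perp_N a$, then $bc\perp_N a$.*

*Proof.* If $a\perp_N b$, every generator of $U_a$ contains an $a'$ with $\varphi(a',b)=\varphi(a,b)$. So this value is the limit. The converse follows from the completeness of $U_a$, and symmetry follows from Lemma 2.2. For ii), note that any $\kappa$ members of $U_a$ have a common element.

For iii), let $C\subseteq N$ have power at most $\mu$. Choose $c'\in N$ with $c'\equiv_{Cab}c$, and then $b'\in N$ with $b'\equiv_{Cac'}b$. Then $b'c'\equiv_{Ca}bc$. ∎

**2.5 Definition.** $M$ is the *sum* over $N$ of its substructures $M_i\supseteq N$ if $N$ is closed in $M$, the sets $M_i-N$ are disjoint and cover $M-N$, and $M_i\perp_N M-M_i$ for each $i$. The empty sum is $N$.

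**2.6 Lemma.**

i) *Let $N$ be closed in $M$, let $E\subseteq M$, and let $N\subseteq M_i\subseteq M$ for $i<\delta$. If $M_i\perp_N E\cup\bigcup_{j<i}M_j$ for all $i$, then $\bigcup M_i$ is the sum of the $M_i$ and $\bigcup M_i\perp_N E$.*

ii) *Let $M$ and $M'$ be the sums over $N$ of the $M_i$ and of the $M_i'$. If each $f_i:M_i\to M_i'$ is an isomorphism over $N$, then so is $\bigcup f_i$.*

iii) *Any family of structures in which $N$ is closed has, after being made disjoint over $N$, a sum over $N$.*

iv) *Suppose $N\subseteq M'\subseteq M$, $N$ is $\kappa$-closed in $M$, and $M'\perp_N M-M'$. Then $M'$ is $\kappa$-closed in $M$. If also $N\subseteq N'\subseteq M''\subseteq M'$, $N'$ is closed in $M'$, and $M''\perp_{N'}M'-M''$, then $M''\perp_{N'}M-M''$.*

*Proof.* i) Take $e\in E$ and tuples $a_1,\dots,a_k$ from distinct $M_i$, listed in increasing order. Downward induction with 2.4 iii) gives $a_{\ge j}\perp_N ea_{<j}$ for every $j$. The case $j=1$ is the independence from $E$. From $a_{>j}\perp_N a_ja_{<j}$ and $a_{<j}\perp_N a_j$ we get $a_{<j}a_{>j}\perp_N a_j$.

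ii) Use induction on the number of summands that a tuple meets outside $N$. If $a$ lies in $M_i$ and $b$ lies outside it, then $\varphi(a,b)=\lim_{a'\to a}\varphi(a',b)$, and $U_a=U_{f_i(a)}$.

iii) For two structures $M,M'$, give $M\cup M'$ the inherited functions. For $a\in M$ and $b\in M'$ define $R(a,b)$ to be $\lim_{a'\to a}R(a',b)$. The same equation then holds for all formulas, since applying a term $t$ carries convergence along $U_a$ to convergence along $U_{t(a)}$. Replacing first $a$ and then $b$ by tuples from $N$ shows that $N$ is closed in $M\cup M'$. In general add the summands one at a time, take unions at limits, and apply i).

iv) Let $a\in M-M'$ and $b\in M'$, and let $C\subseteq M'$ have power at most $\kappa$. By 2.4 there is $a'\in N$ with $a'\equiv_{Cb}a$. This proves the first assertion. For the second, take $b\in M'-M''$ and $C\subseteq M''$ of power at most $\mu$, and choose in addition $b'\in N'$ with $b'\equiv_{Ca'}b$. ∎

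We need the finest way of writing $M$ as a sum over $N$. The essential point is that membership in the same summand has a finite witness.

**2.7 Definition.** Let $N$ be closed in $M$. A finite nonempty $w\subseteq M-N$ is *linked* over $N$ if it has no partition into nonempty sets $u,v$ with $u\perp_N v$. A set $X\subseteq M-N$ is *connected* over $N$ if any two of its points lie in a linked subset of $X$.

The union of two linked sets with a common point is linked, since a partition of the union restricts to a partition of each. So the maximal connected sets partition $M-N$. We call them the *components* of $M$ over $N$.

**2.8 Lemma.** *If $N$ is closed in $M$, then $M$ is the sum over $N$ of the structures $N\cup X$, where $X$ ranges over the components.*

*Proof.* Fix a component $X$. We show by induction on the size of a finite $w\subseteq M-N$ that $w\cap X\perp_N w-X$. If $w$ is linked, one of these sets is empty. Otherwise partition $w$ into nonempty $u\perp_N v$. Let the subscripts $0$ and $1$ denote the parts inside and outside $X$. By induction $u_0\perp_N u_1$ and $v_0\perp_N v_1$. Lemma 2.4 gives $u_0\perp_N v_0u_1v_1$ and $v_0\perp_N u_1v_1$, and then $u_0v_0\perp_N u_1v_1$.

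Thus $X\perp_N M-X$. If $x\in X$ and $f(x)\notin X$, the formula $y=f(x)$ therefore has a solution in $N$. So $N\cup X$ is a substructure. ∎

## 3 Decompositions

**3.1 Notation.** A *tree* is a nonempty set of finite sequences closed under initial segments. Its root is $\langle\rangle$ and its order is $\lhd$. The predecessor of $\eta$ is $\eta^-$, and *successor* means immediate successor. The *rank* of a node is the least ordinal greater than the ranks of its successors, or $\infty$ if the node lies on an infinite branch. The rank of a tree is that of its root.

**3.2 Definition.** Let $\nu\ge\mu$. A *$\nu$-resolution* of $M$ is a system $\langle M_\eta,N_\eta:\eta\in T\rangle$ of substructures, indexed by a tree, such that $M_{\langle\rangle}=M$ and:

i) $|N_\eta|\le\nu$ and $N_{\eta^-}\subsetneq N_\eta\subseteq M_\eta$;

ii) $M_\eta$ is the sum over $N_\eta$ of the $M_\xi$, for $\xi$ a successor of $\eta$;

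iii) if $\eta\lhd\xi$ then $N_\xi-N_\eta$ is connected over $N_\eta$.

At the root, $N_{\eta^-}$ means $\emptyset$. A resolution is a *decomposition* if $T$ is well-founded.

Write $X_\eta=M_\eta-N_{\eta^-}$ and $D_\eta=N_\eta-N_{\eta^-}$. Induction with Lemma 2.6 iv) shows that every $N_\eta$ is closed in $M$ and that
$$X_\eta\perp_{N_{\eta^-}}M-X_\eta\qquad(\eta\ne\langle\rangle).\tag{$*$}$$
In a decomposition, $X_\eta$ is the disjoint union of the $D_\xi$ with $\xi\unrhd\eta$, since any other point of $X_\eta$ would determine an infinite branch. Moreover every subtree $T'$ of $T$ indexes a decomposition of $\bigcup_{\eta\in T'}N_\eta$, with the same $N_\eta$. This is the reason for imposing iii) on the $N_\xi$ and not just on the $M_\xi$.

**3.3 Lemma.** *Let $M$ contain no $\mu$-ladder. Let $\kappa_0=\kappa\ge\mu$ and $\kappa_{n+1}=2^{\kappa_n}$. Then $M$ has a $\beth_\omega(\kappa)$-resolution such that, for $\eta$ of length $n$, $N_\eta$ is $\kappa_n$-full in $M_\eta$ and $|N_\eta|\le\kappa_{n+1}$.*

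We call such a resolution *$\kappa$-full*.

*Proof.* Given $M_\eta$, choose $N_\eta$ as stated, properly containing $N_{\eta^-}$. Give $\eta$ one successor $\xi$ for each component $X$ of $M_\eta$ over $N_\eta$, and put $M_\xi=N_\eta\cup X$. Lemma 2.8 gives ii).

For iii), let $\eta$ have length $n$ and let $\zeta\unlhd\xi$ be a successor of $\eta$. Any $x,y\in N_\xi-N_\eta$ lie in some $w\subseteq X_\zeta$ that is linked over $N_\eta$. By 2.6 iv) and transitivity, $N_\xi$ is $\kappa_{n+1}$-closed in $M_\zeta$. So there is $w'\subseteq N_\xi$ with $w'\equiv_{N_\eta\cup\{x,y\}}w$. This set is linked and contains $x$ and $y$. ∎

**3.4 Lemma.** *Up to isomorphism there are at most $\beth_{\gamma+1}(|\alpha|+2^\nu)$ pairs $(M,P)$ such that $P\subseteq M$, $|M|\le\aleph_\alpha$, and $M$ has a $\nu$-decomposition of rank at most $\gamma$.*

*Proof.* Put $\sigma=|\alpha|+2^\nu$. We prove by induction on $\gamma$ that the bound holds even when the pair is equipped with a map from $\nu$ onto $N_{\langle\rangle}$. There are at most $2^\nu$ possibilities for the enumerated root and the trace of $P$ on it. By induction there are at most $\beth_\gamma(\sigma)$ isomorphism types over the root of summands $(M_\xi,P\cap M_\xi)$. By 2.6 ii) the pair is determined by the multiplicities of these types, and each multiplicity has at most $\sigma$ possible values. ∎

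## 4 Invariants

A structure has many decompositions. We show that any two agree once small parts of the trees are removed. Throughout this section $\nu$ is fixed and all trees are well-founded.

**4.1 Definition.** A *stem* at $\eta\in T$ is a set $U$ of at most $\nu$ nodes $\xi\unrhd\eta$ that contains $\eta$ and every node between $\eta$ and a member of $U$. An *exit* of $U$ is a node outside $U$ whose predecessor is in $U$. By recursion on $T$ define
$$\operatorname{dp}(\eta)=\min_U\ \sup\{\operatorname{dp}(\xi)+1:\xi\text{ is an exit of }U\},$$
where $U$ ranges over the stems at $\eta$.

This is an analogue of Schmidt's rank for rayless graphs [Sc].

If $\xi\unrhd\eta$ then $\operatorname{dp}(\xi)\le\operatorname{dp}(\eta)$. Indeed, let $U$ attain the minimum for $\eta$. If $\xi\in U$, use the part of $U$ above $\xi$. If not, $\xi$ lies at or above an exit, and induction applies. It follows that every stem containing one that attains the minimum also attains it.

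**4.2 Lemma.** *Take two $\nu$-decompositions of $M$, and mark the data of the second with primes. Suppose $X_\eta=X'_{\eta'}$.*

i) *Any stems at $\eta$ and $\eta'$ extend to stems $U$ and $U'$ such that*
$$\{X_\xi:\xi\text{ an exit of }U\}=\{X'_{\xi'}:\xi'\text{ an exit of }U'\}.$$

ii) $\operatorname{dp}(\eta)=\operatorname{dp}(\eta')$.

*Proof.* i) Enlarge the two stems alternately $\omega$ times to obtain $\bigcup_{\xi\in U}D_\xi=\bigcup_{\xi'\in U'}D'_{\xi'}$. Let $Y$ be the rest of $X_\eta$. Both families in the statement partition $Y$. If $\xi$ and $\xi'$ are exits, then $N=N_{\xi^-}$ and $N'=N'_{\xi'^-}$ are disjoint from $Y$.

By symmetry it suffices to show that if $X_\xi$ meets $X'_{\xi'}$ then it is contained in $X'_{\xi'}$. By 3.2 iii), $X_\xi$ is connected over $N$. So if the containment fails, there is $w\subseteq X_\xi$, linked over $N$, such that $u=w\cap X'_{\xi'}$ and $v=w-u$ are both nonempty.

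Let $C\subseteq N$ have power at most $\mu$. As $C\cup v$ is disjoint from $X'_{\xi'}$, $(*)$ gives $u'\in N'$ with $u'\equiv_{Cv}u$. As $u'$ is disjoint from $X_\xi$, $(*)$ and symmetry give $u''\in N$ with $u''\equiv_{Cv}u'$. Hence $u\perp_N v$, a contradiction.

ii) Apply i) to stems that attain the two minima, and use induction on the rank of $\eta$. ∎

## 5 Deep classes have many models

**5.1 Definition.** A hereditary class $\mathbf K$ is *$\nu$-deep* if its members have $\nu$-decompositions of arbitrarily large rank. It is *deep* if it is $\nu$-deep for some $\nu$.

**5.2 Theorem.** *If $\mathbf K$ is hereditary and $\nu$-deep, then $I(\lambda,\mathbf K)=2^\lambda$ for every $\lambda>\nu^+$.*

*Proof.* A well-founded tree of rank at least $\zeta+\lambda^+$ has more than $\lambda$ nodes of rank at least $\zeta$. Hence some node has at least $\lambda$ successors of rank at least $\zeta$. We use this twice.

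Call a tree *thin* if, for every $\beta$, each node has at most $\nu^+$ successors $\xi$ with $\operatorname{dp}(\xi)=\beta$. We claim that for each $\beta<\lambda$ there is $\zeta_\beta$ such that every well-founded tree of rank at least $\zeta_\beta$ has a thin subtree of power at most $\lambda$ in which $\operatorname{dp}(\langle\rangle)=\beta$.

For $\beta=0$ keep only the root. For $\beta>0$ find a node with $\lambda$ successors of rank at least $\sup_{\beta'<\beta}\zeta_{\beta'}$. Keep the path to this node. For each $\beta'<\beta$ keep $\nu^+$ of these successors, and by induction prune the tree above each of them to have $\operatorname{dp}$ equal to $\beta'$. The path is a stem showing that $\operatorname{dp}(\langle\rangle)\le\beta$. Every stem containing the path has exits with every value $\beta'<\beta$. This proves the claim.

Now take a $\nu$-decomposition of a member of $\mathbf K$ in which some node $\eta$ has $\lambda$ successors of rank at least $\sup_{\beta<\lambda}\zeta_\beta$. For nonempty $S\subseteq\lambda$ form a subtree $T_S$ as follows. Keep the path to $\eta$. For each $\beta\in S$ keep $\lambda$ successors of $\eta$, pruned as in the claim to have $\operatorname{dp}$ equal to $\beta$. Then $M^S=\bigcup_{\xi\in T_S}N_\xi$ belongs to $\mathbf K$, has power $\lambda$, and is decomposed by $T_S$.

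Let $U$ be any stem at the root of $T_S$ that contains $\eta$. The number of exits $\xi$ with $\operatorname{dp}(\xi)=\beta$ is $\lambda$ if $\beta\in S$, and by thinness is at most $\nu^+$ otherwise. So Lemma 4.2 shows that $M^S\cong M^{S'}$ implies $S=S'$. ∎

## 6 Infinite branches

**6.1 Definition.** A *$\nu$-thread* is a chain $B_0\subsetneq B_1\subsetneq\cdots$ of structures of power at most $\nu$ such that, for $n<m$, $B_n$ is closed in $B_m$ and $B_m-B_n$ is connected over $B_n$.

Given a thread, define $G^n_\alpha$ by induction on $\alpha$, simultaneously for all $n$, as the sum over $B_n$ of the $G^{n+1}_\beta$ for $\beta<\alpha$. The sum exists by 2.6 iii), since $B_n$ is closed in $B_{n+1}$, which is closed in each summand. By construction $G^0_\alpha$ has a $\nu$-decomposition of rank $\alpha$, indexed by the descending sequences of ordinals below $\alpha$. Each branch is a copy of an initial segment of the thread.

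Without closure under unions, it is not clear that $G^0_\alpha$ belongs to the class. The next lemma finds it inside the structure from which the thread came.

**6.2 Lemma.** *Suppose $\kappa\ge 2^\mu$ and $M$ has a $\kappa$-full resolution with an infinite branch. Then for every $\alpha<\kappa^+$ some substructure of $M$ has a $2^\mu$-decomposition of rank $\alpha$.*

*Proof.* Let $N_0\subseteq N_1\subseteq\cdots$ be the $N_\eta$ along the branch. Put $N_\omega=\bigcup N_n$ and $N_{-1}=\emptyset$. Let $\mathfrak A$ be an elementary submodel of a large $H(\Theta)$ that has power $2^\mu$, is closed under $\mu$-sequences, and contains $\tau$, $\mu$ and $\langle N_n:n<\omega\rangle$. Put $B_n=N_n\cap\mathfrak A$.

The type of a tuple over a subset of $N_\omega\cap\mathfrak A$ of power at most $\mu$ belongs to $\mathfrak A$. So if it is realized in $N_n$, it is realized in $B_n$. It follows that $B_n$ is closed in $N_\omega$ and that
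$$N_n\perp_{B_n}B_{n+1}.$$
If $u,v\in\mathfrak A$ and $u\not\perp_{N_n}v$, a set $C$ witnessing this can be found in $\mathfrak A$, and it also witnesses $u\not\perp_{B_n}v$. Thus a set in $\mathfrak A$ that is linked over $N_n$ is linked over $B_n$. By 3.2 iii) and elementarity, the $B_n$ form a $2^\mu$-thread.

We show by induction on $\alpha<\kappa^+$ that for each $n$ there is a copy $E\subseteq N_n$ of $G^n_\alpha$ over $B_n$ with $E\perp_{B_n}N_{n-1}$. For $\beta<\alpha$ let $E_\beta\subseteq N_{n+1}$ be such a copy of $G^{n+1}_\beta$. We have $E_\beta\perp_{B_{n+1}}N_n$ and $B_{n+1}\perp_{B_n}N_n$. Applying Definition 2.3 twice gives $E_\beta\perp_{B_n}N_n$.

Now $N_n$ is $\kappa_n$-full in $N_{n+1}$, and $E_\beta$ and $N_{n-1}$ have power at most $\kappa_n$. So we can choose successively $E'_\beta\subseteq N_n$ with the same type as $E_\beta$ over
$$B_n\cup N_{n-1}\cup\bigcup_{\beta'<\beta}E'_{\beta'}.$$
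Each $E'_\beta$ is independent of this set over $B_n$. By 2.6 i) and ii), $E=B_n\cup\bigcup_{\beta<\alpha}E'_\beta$ is as required. The case $n=0$ proves the lemma. ∎

## 7 Unstable classes

An unstable hereditary class need only contain well-ordered ladders. We therefore have to recover an ordinal, at least roughly, from a structure that may contain many ladders besides the intended one.

**7.1 Theorem.** *If $\mathbf K$ is hereditary and unstable, then $I(\lambda,\mathbf K)\ge\lambda^+$ for all sufficiently large $\lambda$.*

*Proof.* Call $\langle a_i:i<\beta\rangle$ a *$\varphi$-chain over $c$* if, for distinct $i$ and $j$, $\varphi(a_i,a_j,c)$ holds exactly when $i<j$. Ladders yield chains, so some $\varphi$ has arbitrarily long chains in members of $\mathbf K$. Choose it with the length $n$ of the tuples $a_i$ least. Fix a regular $\theta>\chi$ such that no formula has a chain of length $\theta$ consisting of shorter tuples. Let $\lambda\ge\theta$, and let $r$ be the number of variables of $\varphi$.

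By the Erdős–Rado theorem, some member of $\mathbf K$ contains a $\varphi$-chain $\langle a_\xi:\xi<\lambda^+\rangle$ over some $c$ in which all increasing $r$-tuples have the same type over $c$. For $\lambda\le\alpha<\lambda^+$ let $G_\alpha\in\mathbf K$ be generated by $c$ and the $a_\xi$ with $\xi<\alpha$. We show that every $\varphi$-chain in $G_\alpha$ has length at most the ordinal power $\theta^{\alpha+2}$. Since $G_\beta$ contains a chain of length $\beta$, this gives $\lambda^+$ isomorphism types.

Let $\langle b_i:i<\beta\rangle$ be a $\varphi$-chain over $d$ in $G_\alpha$. Write the $k$-th coordinate of $b_i$ as a term in $c$ and $a_{\xi(i,k)}$, and call $\xi(i,k)$ its *index*. Do the same for $d$. The truth of an instance of $\varphi$ depends only on the terms and the relative order of the indices.

Call $J\subseteq\beta$ of order type $\theta$ *neat* if the following hold.

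- The terms of $b_i$ and the relative order of its indices are the same for all $i\in J$. We call these data the *kind* of $J$.
- Each $\xi(\cdot,k)$ is either constant on $J$ or strictly increasing with supremum $\delta_k$.
- If $\delta_k=\delta_l$, then $\xi(i,k)<\xi(j,l)$ for $i<j$ in $J$.
- No interval $[\xi(\min J,k),\delta_k)$ contains an index of $d$, a constant index, or a $\delta_l$.

Since $\theta>\chi$ is regular, every set of order type $\theta$ has a neat subset.

In a neat set all $n$ indices increase to the same supremum. To see this, group the increasing coordinates by their suprema. For $i<j$ in $J$, pass from $(b_i,b_j)$ to $(b_j,b_i)$ by exchanging one group at a time. Some exchange alters the truth of $\varphi$. Regard the other coordinates at that step as parameters. Then the restrictions of the $b_{i'}$, $i'\in J$, to that group form a chain of length $\theta$. So the group has $n$ members. Write $\ell(J)\le\alpha$ for the common supremum.

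Let $J$ and $J'$ be neat. If $\ell(J)\ne\ell(J')$, then $\varphi(b_i,b_j,d)$ has constant truth value for late $i\in J$ and $j\in J'$, so $\sup J\ne\sup J'$. Suppose instead that $\ell(J)=\ell(J')$ and the kinds agree. For $i\in J$ and all late $j\in J'$, the pair $(b_i,b_j)$ has the terms and index pattern of an increasing pair from $J$, so $i<j$. By symmetry $\sup J=\sup J'$.

Thus for $\delta<\beta$ of cofinality $\theta$ we may define $\ell(\delta)=\ell(J)$ for any neat $J$ cofinal in $\delta$. This function takes each value at most $\chi$ times.

Suppose $\delta<\beta$ is the supremum of an increasing sequence $\langle e_\xi:\xi<\theta\rangle$ of ordinals of cofinality $\theta$. We claim that $\ell(e_\xi)<\ell(\delta)$ for some $\xi$. Thin the sequence so that $\ell(e_\xi)$ strictly increases. From a neat set cofinal in $e_{\xi+1}$ choose $i_\xi>e_\xi$ such that the indices of $b_{i_\xi}$ lie between $\ell(e_\xi)$ and $\ell(e_{\xi+1})$. A neat subset of $\{i_\xi:\xi<\theta\}$ shows that $\ell(\delta)=\sup_\xi\ell(e_\xi)$, which proves the claim.

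It follows by induction on $\gamma$ that $\ell(\zeta+\theta^{\gamma+1})\ge\gamma$ whenever $\zeta+\theta^{\gamma+1}<\beta$: for each $\gamma'<\gamma$, apply the claim to $e_\xi=\zeta+\theta^\gamma\cdot\xi+\theta^{\gamma'+1}$. As $\ell$ is bounded by $\alpha$, we conclude that $\beta\le\theta^{\alpha+2}$. ∎

## 8 The main gap

**8.1 Theorem.** *Let $\mathbf K$ be any hereditary class in a vocabulary whose function symbols are at most unary. One of the following holds.*

i) *There are $\nu$ and $\gamma$ such that every member of $\mathbf K$ has a $\nu$-decomposition of rank at most $\gamma$. For all $\alpha$,*
$$I(\aleph_\alpha,\mathbf K)\le\beth_{\gamma+1}(|\alpha|+2^\nu).$$

ii) *$\mathbf K$ is stable and deep, and $I(\lambda,\mathbf K)=2^\lambda$ for all sufficiently large $\lambda$.*

iii) *$\mathbf K$ is unstable, and $I(\lambda,\mathbf K)\ge\lambda^+$ for all sufficiently large $\lambda$.*

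*Proof.* If $\mathbf K$ is unstable, apply Theorem 7.1. Otherwise fix $\mu\ge\chi$ such that no member has a $\mu$-ladder. If $\mathbf K$ is deep, apply Theorem 5.2.

Suppose $\mathbf K$ is not deep. In particular it is not $2^\mu$-deep, so by Lemma 6.2 there is a $\kappa$ such that all $\kappa$-full resolutions of members of $\mathbf K$ are well-founded. By Lemma 3.3 every member has a $\nu$-decomposition, where $\nu=\beth_\omega(\kappa)$. The ranks are bounded because $\mathbf K$ is not $\nu$-deep. Lemma 3.4 gives the estimate. ∎

By increasing $\gamma$, the bound in i) can be written $\beth_\gamma(|\alpha|+\aleph_0)$. Under GCH, cases ii) and iii) both give $2^\lambda$, so the main gap holds in its usual form for all these classes. By Example 1.4 i), the bound in iii) cannot be raised in ZFC. For classes closed under unions it can, by the following known result.

**8.2 Fact** (Shelah; see [GS] and [Sh2, Chapter III]). *Let $\mathbf K$ be an abstract elementary class whose vocabulary and Löwenheim–Skolem number have size at most $\chi$. Put $H=\beth_{(2^\chi)^+}$. If members of $\mathbf K$ contain $\mu$-ladders for all $\mu<H$, then $I(\lambda,\mathbf K)=2^\lambda$ for all $\lambda\ge H$.*

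**8.3 Theorem.** *Let $\mathbf K$ be a universal class in a vocabulary whose function symbols are at most unary, and let $H=\beth_{(2^\chi)^+}$. Then either*

i) *$I(\lambda,\mathbf K)=2^\lambda$ for every $\lambda\ge H$, or*

ii) *there are $\nu,\gamma<H$ such that every member of $\mathbf K$ has a $\nu$-decomposition of rank at most $\gamma$, and $I(\aleph_\alpha,\mathbf K)\le\beth_\gamma(|\alpha|+\aleph_0)$ for every $\alpha$.*

*Proof.* By Fact 8.2 we may fix $\mu$ with $\chi\le\mu<H$ such that no member has a $\mu$-ladder. Put $\nu=\beth_\omega(\mu)$ and $\zeta=(2^\nu)^+$, so that $\zeta<H$. If the ranks of the $\mu$-full resolutions of members of $\mathbf K$ are bounded below $\zeta$, then Lemmas 3.3 and 3.4 give ii).

Suppose they are not. To a node $\eta$ of such a resolution assign the isomorphism type of the chain $\langle N_\xi:\xi\unlhd\eta\rangle$. There are at most $2^\nu$ types. Call one *persistent* if for every $\beta<\zeta$ it occurs at a node of rank at least $\beta$. As $\zeta$ is regular, some type of a root is persistent, and every persistent type extends to a persistent type one step longer. This yields a $\nu$-thread with $B_0\in\mathbf K$.

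Form the structures $G^0_\alpha$ of Section 6. Since $B_0$ is closed in $G^0_\alpha$, every finitely generated substructure of $G^0_\alpha$ embeds in $B_0$. Hence $G^0_\alpha\in\mathbf K$. So $\mathbf K$ is $\nu$-deep, and Theorem 5.2 gives i). ∎

Theorem 8.1 assumes no closure under unions. We can therefore apply it to the class of all subsets of the models in a given class. In the next result function symbols may have any finite arity.

**8.4 Theorem.** *Let $\mathbf K$ be any abstract elementary class. Let $I^*(\lambda)$ be the number of isomorphism types of pairs $(M,P)$ with $M\in\mathbf K$, $|M|=\lambda$ and $P\subseteq M$. Either $I^*(\lambda)=2^\lambda$ for all sufficiently large $\lambda$, or there is $\gamma$ such that $I^*(\aleph_\alpha)\le\beth_\gamma(|\alpha|+\aleph_0)$ for all $\alpha$.*

*Proof.* Replace the functions and constants by their graphs. Let $\mathbf K'$ be the hereditary class of all substructures of members of $\mathbf K$, and apply Theorem 8.1 to it. In case i), Lemma 3.4 bounds $I^*$. In case iii), Fact 8.2 applies to $\mathbf K$.

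In case ii), note that for $\lambda\ge\mathrm{LS}(\mathbf K)$ every member of $\mathbf K'$ of power $\lambda$ is a subset of a member of $\mathbf K$ of power $\lambda$. Hence $I^*(\lambda)\ge I(\lambda,\mathbf K')=2^\lambda$ for large $\lambda$. ∎

## 9 Problems

A vector space over a fixed field is determined by its dimension, but large vector spaces do not decompose as unions in the sense of Section 3. With functions of several variables, sums must be replaced by the structures they generate, and we know no substitute for the finite witnesses of Definition 2.7.

**Question 1.** Does the spectrum dichotomy of Theorem 8.3 hold for all universal classes?

The next question asks whether well-orders are the only source of intermediate spectra.

**Question 2.** Suppose $\mathbf K$ is as in Theorem 8.1 and $I(\lambda,\mathbf K)<2^\lambda$ for arbitrarily large $\lambda$. Must there be $\nu$ and $\gamma$ with $I(\aleph_\alpha,\mathbf K)\le\aleph_{\alpha+1}^{\nu}+\beth_\gamma(|\alpha|+\aleph_0)$ for all $\alpha$?

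**Question 3.** In Theorem 8.3, can i) be obtained for all $\lambda>\chi$, and ii) with $\gamma<(2^\chi)^+$?
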